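\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\dH}{d_{\mathrm H}}

\title{Strong uniqueness for singular stochastic PDEs\\ with a bounded Borel drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Veretennikov's theorem is shown to hold for stochastic PDEs that exist only after renormalization. To the dynamical $\Phi^4_3$ model, the two-dimensional stochastic Yang--Mills equation or a generalized KPZ system we add an arbitrary bounded Borel function of the whole field, with values in $L^p$, $p>\max(2,d)$. From every initial condition the resulting equation has a pathwise unique strong solution, up to a possible explosion time. This follows from an abstract theorem on stochastic flows that differ from an analytic semigroup by $O(t^\theta)$, where $\theta>0$ may be arbitrarily small. The proof needs no Kolmogorov equation, invariant measure or moment bound on the flow.
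\end{abstract}

\section{Introduction}

This paper is about the following system for an $\R^n$-valued field on the torus $\T^d$:
\begin{equation}\label{spde}
\partial_tu=\Delta u+F(u,\nabla u)+B(u)+g(u)\xi,\qquad u(0)=x .
\end{equation}
Here $\xi=\dot W$ is space--time white noise, and we are in one of three cases.
\begin{itemize}
\item[(I)] $d=1$ and $F=F_2(u)(\nabla u,\nabla u)+F_1(u)\nabla u+F_0(u)$. The functions $F_i$ and $g$ are smooth, and $g$ is matrix valued with bounded inverse. Examples are the coupled KPZ equations and the geometric heat equations of \cite{BGHZ} with invertible noise coefficient.
\item[(II)] $d=2$, $g=I$ and $F=F_1(u)\nabla u+F_0(u)$ with polynomials $F_i$. Examples are $P(\Phi)_2$ and the Yang--Mills equation with DeTurck term \cite{CCHS}.
\item[(III)] $d=3$, $g=I$ and $F=F_0(u)$ is a polynomial of degree at most three. The main example is $\Phi^4_3$.
\end{itemize}
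The solution takes values in the closure $E$ of the smooth functions in the Besov space $\mathcal C^\eta=B^\eta_{\infty,\infty}$, where $\eta<1-d/2$. The products in $F$ have no classical meaning on $E$ and must be renormalized \cite{H}. The only requirement on the drift is that
\[
B:E\to L^p(\T^d;\R^n)\quad\text{is Borel and bounded.}
\]
In particular $B$ may be nonlocal and nowhere continuous. Our goal is pathwise uniqueness.

In $\R^d$, pathwise uniqueness with a bounded Borel drift is the theorem of Zvonkin and Veretennikov \cite{Z,V}. Da Prato, Flandoli, Priola and R\"ockner \cite{DFPR} extended it to
\begin{equation}\label{ou}
dX_t=(AX_t+B(X_t))\,dt+dW_t
\end{equation}
in a Hilbert space, for almost every initial point with respect to the Gaussian invariant measure of the linear equation. Locally bounded drifts and convex potentials were added in \cite{DFPR2,DFRV}, again up to an exceptional set of initial points. For H\"older drifts all initial points are allowed; see \cite{DF} and the recent papers \cite{ABOS,ABGS}. It is noted in \cite{ABGS} that the measurable case is out of reach of the method used there. Much rougher drifts can be treated when they act pointwise on the solution of a one-dimensional heat equation \cite{GP,ABLM,DHL}.

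None of these works involves renormalization. (In \cite{ABOS} the word ``singular'' refers to unbounded operators in the drift.) Irregular drifts have been added to finite-dimensional rough differential equations \cite{DGLL,HL}. For renormalized SPDEs the closest result is the strong Feller theorem of Hairer and Mattingly \cite{HM}, which concerns the laws of the solutions with $B=0$. We know of no published result on pathwise uniqueness for \eqref{spde} with a general Borel drift. The Gaussian Sobolev estimates of \cite{DFPR} are not available here. For example, the $\Phi^4_3$ measure is singular with respect to the free field \cite{BG}, and a general system of type (I) has no known invariant measure.

Let $\Phi_{s,t}(x,W)$ be the flow of \eqref{spde} with $B=0$ and the BPHZ renormalization, sent to a cemetery point at explosion. Its construction is recalled in Section~\ref{sing}. A \emph{solution} of \eqref{spde} is an adapted process such that, almost surely,
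\begin{equation}\label{def}
u_t=\Phi_{0,t}\Big(x,\;W+\int_0^\cdot g(u_r)^{-1}B(u_r)\,dr\Big),\qquad t\ge0 ,
\end{equation}
the integrand being zero after explosion. Thus $u$ solves the renormalized equation, with unchanged counterterms, in which $g(u)\xi$ is replaced by $g(u)\xi+B(u)$. In the linear case \eqref{def} is the usual mild formulation. The main result is the following.

\begin{theorem}\label{main}
Assume {\rm(I)}, {\rm(II)} or {\rm(III)}. Let $\max(2,d)<p<\infty$, and let $\eta<1-d/2$ be sufficiently close to $1-d/2$. Let $B:E\to L^p$ be bounded and Borel.

For every $x\in E$, equation \eqref{spde} has a solution adapted to the filtration of the noise. Any two solutions with the same noise and the same, possibly random, initial condition are indistinguishable. If the solution from $x$ with $B=0$ is almost surely global, so is the solution of \eqref{spde}.
\end{theorem}

By \cite{MW}, the last assertion applies to $\Phi^4_3$. Theorem~\ref{main} is deduced from the abstract Theorem~\ref{abs} below. As a by-product, the linear case of Theorem~\ref{abs} gives the result of \cite{DFPR} without an exceptional set.

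The proof has two parts. Let $X,Y$ be two solutions at distance about $2^{-j}$. Section~\ref{smooth} shows that, for every bounded Borel $f$,
\[
\int_s^t\big(f(X_r)-f(Y_r)\big)\,dr\quad\text{has size}\quad 2^{-j}\sqrt{j(t-s)} .
\]
This is an estimate of Davie's type \cite{D}. It is derived from a first-order bound on the Hellinger distance between transition probabilities. The loss $\sqrt j$ is just small enough for an Osgood-type iteration, as in \cite{D,FHL,ABLM}.

Section~\ref{proof} transports this cancellation through the singular flow. We follow the pattern of mild and stochastic sewing \cite{GT,L}. However, our bound for the sewing defect on an interval of length $\tau$ is only of order $\tau^{1/2+\theta}$, and stochastic sewing needs a conditional mean of order at least $\tau$. The key observation is that, by the Markov property, this conditional mean equals $f(X_s)-f(Y_s)$ for a Borel function $f$ of size $\tau^{1+\theta}$. The defect at each scale is therefore another bounded Borel drift, and the first estimate applies to it.

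Section~\ref{examples} verifies the abstract assumptions for \eqref{ou} and \eqref{spde}. Two auxiliary lemmas are proved in the Appendix.

\subsection{Assumptions and preliminaries}

Let $W$ be a cylindrical Wiener process on a separable Hilbert space $H$. We view it as a random element of the space $\mathcal W$ of continuous paths, starting at $0$, in a larger Hilbert space. Filtrations satisfy the usual conditions. Put
\[
\vartheta_sw=w(s+\cdot)-w(s),\qquad W^h=W+\int_0^\cdot h_r\,dr .
\]

\begin{hypothesis}\label{h1}
$V$ is a separable closed subspace of $L^p(\mathcal O)$, where $\mathcal O$ is a $\sigma$-finite measure space and $2<p<\infty$, and $V$ is continuously embedded in $H$. The state space $E$ is a separable Banach space. Both $V$ and $E$ are continuously embedded in one Hausdorff locally convex space. The family $(S_t)$ is a strongly continuous contraction semigroup on $E$ and on $V$, analytic on $V$. The map $G:E\to\mathcal L(V)$ has invertible values, and $G$ and $G^{-1}$ are bounded on bounded sets. For some $\theta\in(0,1/2]$,
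\begin{align}
\|S_tv\|_E&\le Ct^{\theta-1/2}|v|_V, &&0<t\le1,\label{SV}\\
\|G(x)-G(y)\|_{\mathcal L(V)}&\le C\big(\|x-S_ty\|_E+t^\theta\big), &&0\le t\le1,\label{G}
\end{align}
the second bound being uniform for $x,y$ in bounded sets.
\end{hypothesis}

We set $|v|_V=\infty$ for $v\notin V$. Since $V$ is reflexive, $|\cdot|_V$ is then lower semicontinuous on $E$. The closed ball of radius $R$ in $E$ is $E_R$, and $\bar E=E\cup\{\partial\}$.

A \emph{control} is a progressively measurable $V$-valued process $h$ with locally square integrable paths. The law of $W^h$ on any bounded time interval is absolutely continuous with respect to Wiener measure.

\begin{hypothesis}\label{h2}
We are given a Borel map $(s,t,x,w)\mapsto\Phi_{s,t}(x,w)\in\bar E$, for $0\le s\le t$, $x\in\bar E$, $w\in\mathcal W$, with $\Phi_{s,t}(\partial,w)=\partial$ and $\Phi_{s,t}(x,w)=\Phi_{0,t-s}(x,\vartheta_sw)$. For every $t'>t$, $\Phi_{0,t}(x,w)$ depends on $w$ only through $w|_{[0,t']}$. Moreover:
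\begin{itemize}
\item[(i)] For almost every $w$, $\Phi_{s,s}$ is the identity and $\Phi_{u,t}\circ\Phi_{s,u}=\Phi_{s,t}$ for all $s\le u\le t$. The set of $(s,t,x)$ with $\Phi_{s,t}(x)\ne\partial$ is open and $\Phi$ is continuous on it. If a trajectory reaches $\partial$, its norm tends to infinity as that time is approached.
\item[(ii)] Put $N_{s,t}=\Phi_{s,t}-S_{t-s}$. For every $R$ and almost every $w$ there is $r>0$ such that, for $0\le s\le t\le r$, $v\in V$ and $x,y,x+v,y+v\in E_R$,
\begin{gather}
\|N_{s,t}(x)\|_E\le(t-s)^\theta,\label{a}\\
|N_{s,t}(x+v)-N_{s,t}(x)|_V+(t-s)^{1/2}\|N_{s,t}(x+v)-N_{s,t}(x)\|_E\le(t-s)^\theta|v|_V,\label{b}\\
|N_{s,t}(x+v)-N_{s,t}(x)-N_{s,t}(y+v)+N_{s,t}(y)|_V\le|v|_V\|x-y\|_E.\label{c}
\end{gather}
\item[(iii)] Let $h$ be a control, $x$ be $\F_0$-measurable and $X_t=\Phi_{0,t}(x,W^h)$. Almost surely, for every compact interval preceding the explosion of $X$ there is $K<\infty$ such that, for $s,t$ in that interval with $0\le t-s\le1/K$,
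\[
\Big|X_t-\Phi_{s,t}(X_s,W)-\int_s^tS_{t-r}G(X_r)h_r\,dr\Big|_V\le K(t-s)^\theta\int_s^t|h_r|_V\,dr .
\]
\end{itemize}
\end{hypothesis}

Condition (ii) expresses subcriticality, and (iii) says that the noise enters through $G$. No integrability of the random constants $1/r$ and $K$ is assumed. Since (i) can be tested on bounded time intervals, it also holds for $W^h$. When the noise is omitted from the notation, it is $W$.

\begin{theorem}\label{abs}
Assume Hypotheses \ref{h1} and \ref{h2}. Let $b:E\to V$ be bounded and Borel, and set $b(\partial)=0$. For every $\F_0$-measurable initial condition $x\in E$, pathwise uniqueness holds for
\begin{equation}\label{eq}
X_t=\Phi_{0,t}\Big(x,\;W+\int_0^\cdot b(X_r)\,dr\Big),\qquad t\ge0,
\end{equation}
and there is a solution adapted to the filtration generated by $x$ and $W$.
\end{theorem}

\section{Smoothing properties and an averaging estimate}\label{smooth}

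\subsection{Localization and weak solutions}

Fix $R\ge5$. In Sections \ref{smooth} and \ref{proof}, constants are deterministic and depend only on $R$, on $\sup|b|_V$ and on the data of the two hypotheses.

Let $\zeta(w)$ be the supremum of the $r\le1$ for which \eqref{a}--\eqref{c} hold on $[0,r]$. It is an almost surely positive stopping time. By continuity and lower semicontinuity, the three bounds hold on the closed interval $[0,\zeta]$. Write $\zeta_s=\zeta(\vartheta_sW)$. For a finite stopping time $T$, the variable $\zeta_T$ is independent of $\F_T$ and has the law of $\zeta_0$. Also,
\begin{equation}\label{mono}
s+\zeta_s\ge\zeta_0\qquad\text{if }s\le\zeta_0 .
\end{equation}

The next lemma makes the constant in (iii) deterministic.

\begin{lemma}\label{var}
Let $X$ be as in Hypothesis \ref{h2}(iii). Almost surely, whenever $0\le t-s\le\zeta_s$, $\sup_{[s,t]}\|X\|_E<R$ and $\bar h=\sup_{[s,t)}|h|_V<\infty$,
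\begin{align}
\Big|X_t-\Phi_{s,t}(X_s)-\int_s^tS_{t-r}G(X_r)h_r\,dr\Big|_V&\le C\bar h\,(t-s)^{1+\theta},\label{v1}\\
\|X_t-\Phi_{s,t}(X_s)\|_E&\le C\bar h\,(t-s)^{1/2+\theta}.\label{v2}
\end{align}
\end{lemma}

Let $P_t(x,\cdot)$ be the law of $\Phi_{0,t}(x,W)$ on $\bar E$. The following facts come from Girsanov's theorem.

\begin{lemma}\label{weak}
Equation \eqref{eq} has a weak solution for every initial law. There is a Borel family $(\mathbb Q_x)$ such that, for every solution and every finite stopping time $T$, the pair $(X_{T+\cdot},\vartheta_TW)$ is again a solution, and its law given $\F_T$ is $\mathbb Q_{X_T}$. The transition probability $Q_t(x,\cdot)$ of $X$ has a density $q$ with respect to $P_t(x,\cdot)$, and
\begin{equation}\label{chi}
\int(q-1)^2\,dP_t(x,\cdot)\le Ct,\qquad x\in\bar E,\quad t\le1 .
\end{equation}
If $\varphi(X_r)$ is real and square integrable, the increments of the martingale $\E[\varphi(X_r)\mid\F_u]$, $u\le r$, are It\^o integrals with respect to $W$.
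\end{lemma}

Both lemmas are proved in the Appendix.

\subsection{A Hellinger estimate}

Write $\dH(\mu,\nu)^2=\int(\sqrt{d\mu}-\sqrt{d\nu})^2$. We use coupling by a shift of the noise, in the spirit of \cite{ATW,HM}. The shift is restarted whenever the local bounds on the flow expire. This gives a Lipschitz estimate even if the flow can explode.

\begin{proposition}\label{hell}
There is $t_0\in(0,1]$ such that, for $0<t\le t_0$ and $x,y\in E_{R-1}$,
\[
\dH\big(P_t(x,\cdot),P_t(y,\cdot)\big)\le Ct^{-1/2}|x-y|_V .
\]
\end{proposition}

\begin{proof}
Assume $x-y\in V$. Put $\ell_n=2^{-n-1}t$, $T_0=0$ and $T_{n+1}=T_n+\ell_n\wedge\zeta_{T_n}$, so that $T_n\uparrow T_\infty\le t$. Let $X=\Phi_{0,\cdot}(x,W)$ and $Y=\Phi_{0,\cdot}(y,W^h)$, where $h$ is defined recursively as follows. Set
\[
v_n=X_{T_n}-Y_{T_n},\qquad \Omega_n=\{|v_i|_V^2\le\ell_i\text{ for all }i\le n\},\qquad\Omega_{-1}=\Omega,
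\]
\[
h_r=\one_{\Omega_n}\,\ell_n^{-1}G(Y_{T_n})^{-1}S_{r-T_n}v_n\quad\text{for }T_n\le r<T_{n+1},\qquad h_r=0\quad\text{for }r\ge T_\infty .
\]
Work on $\Omega_n$. As long as $\|Y\|_E<R$, we have $|h_r|_V\le C\ell_n^{-1/2}$ on the $n$th interval. There \eqref{a} and \eqref{v2} give
\begin{equation}\label{wander}
\|Y_r-S_{r-T_n}Y_{T_n}\|_E\le C\ell_n^\theta ,
\end{equation}
and the same holds for $X$. Take $t_0$ so small that $\sum_nC\ell_n^\theta\le1/2$. By induction and continuity, $X$ and $Y$ stay in $E_{R-1/2}$ up to $T_{n+1}$.

By \eqref{G} and \eqref{wander}, $\|G(Y_r)G(Y_{T_n})^{-1}-I\|\le C\ell_n^\theta$. Hence \eqref{b} and \eqref{v1} yield, with $\delta=T_{n+1}-T_n$,
\[
\big|v_{n+1}-(1-\delta/\ell_n)S_\delta v_n\big|_V\le C\ell_n^\theta|v_n|_V .
\]
Now $\delta=\ell_n$ unless $\zeta_{T_n}<\ell_n$, and $\zeta_{T_n}$ is independent of $\F_{T_n}$. After decreasing $t_0$ we get
\[
\E\big[\one_{\Omega_n}|v_{n+1}|_V^2\big]\le\big(2\P(\zeta_0<t_0)+Ct_0^{2\theta}\big)\E\big[\one_{\Omega_n}|v_n|_V^2\big]\le\tfrac14\E\big[\one_{\Omega_{n-1}}|v_n|_V^2\big].
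\]
With Chebyshev's inequality this gives
\[
\E\int_0^\infty|h_r|_H^2\,dr+\P\Big(\bigcup_n\Omega_n^c\Big)\le C\sum_n\frac{4^{-n}}{\ell_n}|x-y|_V^2\le\frac Ct|x-y|_V^2 .
\]

On $\bigcap_n\Omega_n$ both processes are bounded on $[0,T_\infty)$ and $v_n\to0$. So $X_{T_\infty}=Y_{T_\infty}$, and $X_t=Y_t$ by the flow property. Therefore $\dH(P_t(x,\cdot),\operatorname{Law}Y_t)^2\le2\P(\bigcup_n\Omega_n^c)$. On the other hand, the relative entropy of $W^h$ with respect to Wiener measure is at most $\frac12\E\int|h|_H^2\,dr$ (see \cite{Leh}). This entropy dominates $\dH(\operatorname{Law}Y_t,P_t(y,\cdot))^2$. The triangle inequality ends the proof.
\end{proof}

We transfer this estimate to $Q_t$. Absolute values, squares and square roots of elements of $L^p(\mathcal O)$ are taken pointwise on $\mathcal O$. For a bounded Borel $f:\bar E\to V$, let
\[
\sd_tf(x)=\big(Q_t(f^2)(x)-(Q_tf(x))^2\big)^{1/2}\in L^p(\mathcal O).
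\]

\begin{lemma}\label{grad}
Let $\sup|f|_V\le1$, $0<t\le t_0$ and $x,y\in E_{R-1}$ with $x-y\in V$. For an integer $j\ge1$ put $\delta=|x-y|_V+2^{-j}$. Then, almost everywhere on $\mathcal O$,
\[
|Q_tf(x)-Q_tf(y)|\le\frac{C\delta}{\sqrt t}\big(\sd_tf(x)+\sd_tf(y)\big)+e,
\qquad |e|_{L^p}\le Cj\delta+2\cdot\one_{\{t\le C\delta^2\}} .
\]
\end{lemma}

\begin{proof}
The claim is trivial if $t\le C\delta^2$. So we may assume that $\mu=P_t(x,\cdot)$ and $\nu=P_t(y,\cdot)$ satisfy $\dH(\mu,\nu)\le1/2$.

With $t_k=2^{-k}t$, telescoping gives
\[
Q_t-P_t=\sum_{k=1}^{2j}P_{t_k}(Q_{t_k}-P_{t_k})Q_{t-2t_k}+(Q_{t_{2j}}-P_{t_{2j}})Q_{t-t_{2j}} .
\]
By \eqref{chi}, $Q_s-P_s$ has norm at most $C\sqrt s$ on bounded $V$-valued functions. Total variation is at most $2\dH$. By Proposition~\ref{hell}, each term of the sum, applied to $f$, therefore varies by at most $C\delta$ between $x$ and $y$. The last term is bounded by $C2^{-j}$. Thus $Q_tf(x)-Q_tf(y)$ differs from $\mu f-\nu f$ by at most $Cj\delta$ in $V$.

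Write $\sd_\mu$ for the standard deviation under $\mu$. Applying the Cauchy--Schwarz inequality to $\int(f-\mu f)\,d(\mu-\nu)$ gives, pointwise on $\mathcal O$,
\[
|\mu f-\nu f|\le\dH(\mu,\nu)\big(\sd_\mu f+\sd_\nu f+|\mu f-\nu f|\big),
\]
and the last term can be absorbed. Finally, with $q$ as in \eqref{chi},
\[
(\sd_\mu f)^2\le\int(f-Q_tf(x))^2\,d\mu\le2(\sd_tf(x))^2+\int_{\{q<1/2\}}(f-Q_tf(x))^2\,d\mu .
\]
The last integral has $L^{p/2}(\mathcal O)$ norm at most $4\mu(q<1/2)\le Ct$. It contributes at most $C\delta$ to $|e|_{L^p}$. The same applies to $\nu$.
\end{proof}

\subsection{The averaging estimate}

From now on $X$ and $Y$ are solutions of \eqref{eq} on one filtered space, with the same $W$. For a real or $V$-valued random variable, $\|\cdot\|_p$ is the norm in $L^p(\Omega)$ or $L^p(\Omega;V)$.

\begin{proposition}\label{davie}
Let $j\ge1/t_0$, and let $\sigma\le1/j$ be a stopping time such that $X$ and $Y$ lie in $E_{R-1}$ on $[0,\sigma]$. Put
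\[
D_u=2^{-j}+\sup_{v\le u\wedge\sigma}|X_v-Y_v|_V,\qquad D=D_\sigma .
\]
For every Borel $f:\bar E\to V$ with $\sup|f|_V\le1$ and all $0\le s\le t\le1/j$,
\begin{equation}\label{dav}
\Big\|\one_{\{t\le\sigma\}}\int_s^tS_{t-r}\big(f(X_r)-f(Y_r)\big)\,dr\Big\|_p\le C\sqrt{j(t-s)}\,\|D\|_p .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction.} Let $A$ be the generator of $S$ on $V$ and $m_r=\int_r^t(f(X_v)-f(Y_v))\,dv$. The integral in \eqref{dav} equals $S_{t-s}m_s-\int_s^tAS_{t-r}m_r\,dr$, and $\|AS_{t-r}\|_{\mathcal L(V)}\le C/(t-r)$. It is therefore enough to prove \eqref{dav} without the semigroup.

For $u\le r$ let
\[
M^r_u=\E[f(X_r)-f(Y_r)\mid\F_{u\wedge\sigma}],\qquad \underline r=s\vee(r-j^{-2}).
\]
On $\{t\le\sigma\}$ we have $m_s=I_1+I_2$, where
\[
I_1=\int_s^tM^r_{\underline r}\,dr,\qquad I_2=\int_s^t\big(M^r_r-M^r_{\underline r}\big)\,dr .
\]

\emph{Step 2. A pointwise bound.} We fix jointly measurable versions and regard all processes as real valued, indexed by a point of $\mathcal O$. Fix $r$. Let $L_u$ be the sum of the brackets of the martingales $\E[f(X_r)\mid\F_u]$ and $\E[f(Y_r)\mid\F_u]$. For $u<r$ put $\bar u=u\wedge\sigma$ and
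\[
c_u=\E\big[L_{(\bar u+r)/2}-L_{\bar u}\mid\F_{\bar u}\big].
\]
Since $c_u\le\E[f(X_r)^2+f(Y_r)^2\mid\F_{\bar u}]$, we have $|c_u|_{L^{p/2}}\le2$.

Apply Lemma~\ref{grad}, with time $(r-\bar u)/2$, to the function $Q_{(r-\bar u)/2}f$ and the points $X_{\bar u},Y_{\bar u}$. By the strong Markov property the two variances add up to $c_u$. Thus
\begin{equation}\label{point}
(M^r_u)^2\le\frac{CD_u^2c_u}{r-\bar u}+e_u^2,\qquad |e_u|_{L^p}\le CjD+C\one_{\{r-u\le CD^2\}} .
\end{equation}
In particular $|M^r_u|_V\le CD\big((r-u)^{-1/2}+j\big)$. Since $j(t-s)\le1$, it follows that
\[
|I_1|_V\le CD\big(\sqrt{t-s}+j(t-s)\big)\le CD\sqrt{j(t-s)} .
\]

\emph{Step 3. The bracket of $I_2$.} By Lemma~\ref{weak}, $dM^r_u=\langle Z^r_u,dW_u\rangle$. By the stochastic Fubini theorem, $I_2$ is an It\^o integral with bracket
\[
\int_s^t\Big|\int_s^t\one_{\{\underline r<u<r\}}Z^r_u\,dr\Big|_H^2du\le Cj\int_s^tJ^r\,dr,
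\qquad J^r=\int_{\underline r}^r(r-u+4^{-j})\,d\langle M^r\rangle_u .
\]
Here we used the Cauchy--Schwarz inequality and $\int_0^1(a+4^{-j})^{-1}da\le Cj$. In view of the Burkholder--Davis--Gundy and Minkowski inequalities, it remains to prove that
\begin{equation}\label{J}
\|J^r\|_{L^{p/2}(\Omega\times\mathcal O)}\le C\|D\|_p^2 .
\end{equation}

\emph{Step 4. Proof of \eqref{J}.} Let $T$ be a stopping time with values in $[\underline r,r]$, and write $\E_T=\E[\,\cdot\mid\F_T]$. It\^o's formula for $(r-u+4^{-j})(M^r_u)^2$ gives
\begin{equation}\label{ito}
\E_T\int_T^r(r-u+4^{-j})\,d\langle M^r\rangle_u\le\E_T\Big[4^{-j}(M^r_r)^2+\int_T^r(M^r_u)^2\,du\Big].
\end{equation}
We insert \eqref{point} and consider its first term. The times $u\ge\sigma$ contribute at most $CD^2c_\sigma\one_{\{\sigma<r\}}$. For the times $u<\sigma$, note that for fixed $v<r$ the set $\{u:u\le v\le(u+r)/2\}$ has measure $\log2$ with respect to $du/(r-u)$. Since $D_u$ is adapted and increasing,
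\[
\E_T\int_T^r\one_{\{u<\sigma\}}\frac{D_u^2c_u}{r-u}\,du\le\E_T\int_T^rD_v^2\,dL_v\le\E_T\big[D^2\big(f(X_r)^2+f(Y_r)^2\big)\big].
\]
For the second inequality, write $D_v^2=\int_0^\infty\one_{\{D_v^2>\lambda\}}d\lambda$. At the first time $T'\ge T$ at which $D_v^2$ passes $\lambda$, use $\E_{T'}[L_r-L_{T'}]\le\E_{T'}[f(X_r)^2+f(Y_r)^2]$.

Hence the left side of \eqref{ito} is at most $\E_T\Gamma$, where
\[
\Gamma=4^{-j}(M^r_r)^2+CD^2\big(c_\sigma\one_{\{\sigma<r\}}+f(X_r)^2+f(Y_r)^2\big)+\int_{\underline r}^re_u^2\,du .
\]
This variable does not depend on $T$. Because $r-\underline r\le j^{-2}$, it satisfies $|\Gamma|_{L^{p/2}(\mathcal O)}\le CD^2$.

The Garsia--Neveu lemma \cite[VI.99]{DM} states that a continuous adapted increasing process $J$, starting at $0$, with $\E_T[J_\infty-J_T]\le\E_T\Gamma$ for all stopping times $T$, satisfies $\E J_\infty^a\le a^a\,\E\Gamma^a$ for $a\ge1$. Taking $a=p/2$ and integrating over $\mathcal O$ gives \eqref{J}.
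\end{proof}

\section{Proof of Theorem \ref{abs}}\label{proof}

The effect of the drift on $[s,t]$ is
\[
\rho^X_{s,t}=X_t-\Phi_{s,t}(X_s).
\]
For any quantity $\phi$ attached to a solution, write $\Delta\phi=\phi^X-\phi^Y$. Let $f_0=\one_{E_R}Gb$. By Lemma~\ref{var}, \eqref{a} and continuity, there are $C_0\ge1$ and $t_1>0$, with $2C_0t_1^\theta\le1-2^{-\theta}$, such that $X_s\in E_{R-2}$ and $0\le t-s\le t_1\wedge\zeta_s$ imply
\begin{equation}\label{basic}
\begin{aligned}
|\rho^X_{s,t}|_V&\le C_0(t-s),&\qquad \Big|\rho^X_{s,t}-\int_s^tS_{t-r}f_0(X_r)\,dr\Big|_V&\le C_0(t-s)^{1+\theta},\\
\|\rho^X_{s,t}\|_E&\le C_0(t-s)^{1/2+\theta},& \|X_t\|_E&\le\|X_s\|_E+C_0(t-s)^\theta .
\end{aligned}
\end{equation}
For $\tau\le t_1$ set $R(\tau)=R-2-C_0\tau^\theta/(1-2^{-\theta})\ge R-3$. Then $R(\tau/2)-R(\tau)=C_0\tau^\theta$. So a solution starting in $E_{R(\tau)}$ stays in $E_{R(\tau/2)}$ up to time $\tau\wedge\zeta_0$.

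\begin{proposition}\label{key}
There are constants $c\in(0,t_1]$, $\Lambda$ and $C_1$ with the following property. Let $j\ge1/t_0$ and $0<\tau\le c/j$. Let $X,Y$ be any two solutions with $X_0,Y_0\in E_{R(\tau)}$, and put
\[
\delta_0=\big\|2^{-j}+|X_0-Y_0|_V\big\|_p,\qquad \sigma=\tau\wedge\zeta_0,\qquad D=2^{-j}+\sup_{t\le\sigma}|X_t-Y_t|_V .
\]
Then
\begin{align}
\|\one_{\{\tau\le\zeta_0\}}\Delta\rho_{0,\tau}\|_p&\le\Lambda\sqrt{j\tau}\,\delta_0,\label{k1}\\
\|D\|_p&\le2C_1\delta_0.\label{k2}
\end{align}
\end{proposition}

\begin{proof}
Assume $\delta_0<\infty$. Fix $j$ and take $\Lambda\ge2C_0$. For $\tau\le4^{-j}$, \eqref{k1} follows from \eqref{basic}. It therefore suffices to assume \eqref{k1} for all lengths at most $\tau/2$ and all pairs of solutions, and to deduce \eqref{k2} and \eqref{k1} for the length $\tau$. The constants $C,C_1,C_2$ below do not depend on $\Lambda$ or $c$.

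For $0\le s\le t\le\tau$ let $\Omega_{s,t}=\{s\le\sigma,\ t-s\le\zeta_s\}$. By \eqref{mono}, this event contains $\{t\le\sigma\}$. Restart the solutions at time $s$ and condition on $\{s\le\sigma\}\in\F_s$. On this event $X_s,Y_s\in E_{R(\tau/2)}$, so the induction hypothesis gives
\begin{equation}\label{ind}
\|\one_{\Omega_{s,t}}\Delta\rho_{s,t}\|_p\le\Lambda\sqrt{j(t-s)}\,\|D\|_p\qquad\text{if }t-s\le\tau/2 .
\end{equation}
Throughout, $\tau_k=2^{-k}\tau$.

\medskip
\emph{Step 1. Proof of \eqref{k2}.} By \eqref{b}, for $s\le t\le\sigma$,
\[
|X_t-Y_t|_V\le\big(1+(t-s)^\theta\big)|X_s-Y_s|_V+|\Delta\rho_{s,t}|_V .
\]
Taking $s=0$ shows that $\|D\|_p<\infty$. By lower semicontinuity, the supremum defining $D$ may be restricted to dyadic points of $[0,\tau)$. Each of these is reached from $0$ by using at most one dyadic interval of each length $\tau_k$, $k\ge1$. Hence
\[
D\le C\Big(2^{-j}+|X_0-Y_0|_V+\sum_{k\ge1}\max_{[s,t]}\one_{\Omega_{s,t}}|\Delta\rho_{s,t}|_V\Big),
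\]
the maximum being over the $2^k$ dyadic intervals of length $\tau_k$. By \eqref{ind}, this maximum has norm at most $2^{k/p}\Lambda\sqrt{j\tau_k}\|D\|_p$. The series converges because $p>2$, and so
\[
\|D\|_p\le C_1\delta_0+C_1\Lambda\sqrt c\,\|D\|_p .
\]
This gives \eqref{k2} provided $C_1\Lambda\sqrt c\le1/2$.

\medskip
\emph{Step 2. The sewing defect.} For $s\le u\le t$, on $\Omega_{s,t}$, the flow property gives
\begin{equation}\label{psi}
\psi^X_{s,u,t}:=\rho^X_{s,t}-S_{t-u}\rho^X_{s,u}-\rho^X_{u,t}=N_{u,t}(X_u)-N_{u,t}(\hat X),\qquad\hat X=\Phi_{s,u}(X_s).
\end{equation}
By \eqref{b} and \eqref{basic},
\begin{equation}\label{psi1}
|\psi^X_{s,u,t}|_V\le C_0(t-s)^{1+\theta}.
\end{equation}
This bound uses only $X_s\in E_{R-2}$ and $t-s\le t_1\wedge\zeta_s$.

Let $v=\hat X-\hat Y$. Then $|v|_V\le2D$ and $X_u=Y_u+v+\Delta\rho_{s,u}$. With $N=N_{u,t}$,
\[
\Delta\psi_{s,u,t}=\big[N(X_u)-N(Y_u+v)\big]+\big[N(Y_u+v)-N(Y_u)-N(\hat Y+v)+N(\hat Y)\big].
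\]
All these points lie in $E_R$; note that $Y_u+v=\hat X+\rho^Y_{s,u}$. By \eqref{b}, the first bracket is at most $(t-s)^\theta|\Delta\rho_{s,u}|_V$. By \eqref{c}, the second is at most $2D\|\rho^Y_{s,u}\|_E$. With \eqref{basic} and \eqref{ind} we obtain
\begin{equation}\label{psi2}
\|\one_{\Omega_{s,t}}\Delta\psi_{s,u,t}\|_p\le C\Lambda(t-s)^\theta\sqrt{j(t-s)}\,\|D\|_p\qquad\text{if }u-s\le\tau/2 .
\end{equation}

\medskip
\emph{Step 3. Expansion along shifted grids.} Work on $\{\tau\le\zeta_0\}$. For $z\in[0,\tau)$ and $k\ge1$, let $\pi_k(z)$ be the partition of $[0,\tau]$ by the points of $z+\tau_k\mathbb Z$, and set
\[
\Sigma_k=\sum_{[s,t]\in\pi_k(z)}S_{\tau-t}\Delta\rho_{s,t}.
\]
By \eqref{basic}, $\Sigma_k$ converges to $\Sigma_\infty=\int_0^\tau S_{\tau-r}(f_0(X_r)-f_0(Y_r))\,dr$. By \eqref{psi},
\[
\Delta\rho_{0,\tau}-\Sigma_1=\sum_{[s,u]\in\pi_1(z)}\Delta\psi_{s,u,\tau},
\]
a sum of at most three terms. Likewise, $\Sigma_k-\Sigma_{k+1}$ is the sum of $S_{\tau-t}\Delta\psi_{s,u,t}$ over the intervals $[s,t]\in\pi_k(z)$ that $\pi_{k+1}(z)$ splits at a point $u$. Apart from at most two intervals at the ends, these have length $\tau_k$ and $u$ is the midpoint. Let $\mathcal I_k(z)=(z+\tau_k\mathbb Z)\cap[0,\tau-\tau_k]$ and $\psi_k(s)=\psi_{s,s+\tau_{k+1},s+\tau_k}$. We have shown that
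\begin{equation}\label{exp}
\Delta\rho_{0,\tau}=\Sigma_\infty+\sum_{k\ge1}\ \sum_{s\in\mathcal I_k(z)}S_{\tau-\tau_k-s}\,\Delta\psi_k(s)+\mathcal E(z),
\end{equation}
where $\mathcal E(z)$ collects the first three terms and the end terms. The series converges absolutely by \eqref{psi1}. By \eqref{psi2} and the triangle inequality,
\begin{equation}\label{ends}
\|\one_{\{\tau\le\zeta_0\}}\mathcal E(z)\|_p\le C\Lambda\tau^\theta\sqrt{j\tau}\,\|D\|_p .
\end{equation}

\medskip
\emph{Step 4. The defects as Borel drifts.} For $k\ge1$ define
\[
f_k(x)=\one_{E_{R-2}}(x)\,\frac1{\tau_k}\,\E^{\mathbb Q_x}\big[\one_{\{\tau_k\le\zeta_0\}}\psi_k^X(0)\big].
\]
This function is Borel, and $\sup|f_k|_V\le C_0\tau_k^\theta$ by \eqref{psi1}. Put
\[
\Theta_k(s)=\one_{\Omega_{s,s+\tau_k}}\Delta\psi_k(s)-\one_{\{s\le\sigma\}}\tau_k\big(f_k(X_s)-f_k(Y_s)\big).
\]
It is $\F_{s+\tau_k}$-measurable. By Lemma~\ref{weak}, the conditional laws of both solutions are given by the same family $(\mathbb Q_x)$. Therefore $\E[\Theta_k(s)\mid\F_s]=0$.

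For fixed $z$, the variables $S_{\tau-\tau_k-s}\Theta_k(s)$, $s\in\mathcal I_k(z)$, are thus at most $2^k$ martingale differences. Burkholder's inequality, applied pointwise on $\mathcal O$, and Minkowski's inequality give $\|\sum d_i\|_p^2\le C\sum\|d_i\|_p^2$ for $V$-valued martingale differences $d_i$. Centering at most doubles the norm in \eqref{psi2}. Hence
\begin{equation}\label{fluct}
\Big\|\sum_{s\in\mathcal I_k(z)}S_{\tau-\tau_k-s}\Theta_k(s)\Big\|_p\le C\Lambda\tau_k^\theta\sqrt{j\tau}\,\|D\|_p .
\end{equation}
The remaining part of the $k$th sum in \eqref{exp} becomes a time integral when averaged over $z$:
\[
\frac1\tau\int_0^\tau\sum_{s\in\mathcal I_k(z)}\tau_kS_{\tau-\tau_k-s}\big(f_k(X_s)-f_k(Y_s)\big)\,dz=\int_0^{\tau-\tau_k}S_{\tau-\tau_k-s}\big(f_k(X_s)-f_k(Y_s)\big)\,ds .
\]
By Proposition~\ref{davie}, on $\{\tau\le\zeta_0\}$ this has norm at most $C\tau_k^\theta\sqrt{j\tau}\|D\|_p$. The same proposition bounds $\Sigma_\infty$ there by $C\sqrt{j\tau}\|D\|_p$.

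Now average \eqref{exp} over $z$, use \eqref{ends} and \eqref{fluct}, and sum over $k$. With \eqref{k2} this gives
\[
\|\one_{\{\tau\le\zeta_0\}}\Delta\rho_{0,\tau}\|_p\le C_2(1+\Lambda\tau^\theta)\sqrt{j\tau}\,\|D\|_p\le2C_1C_2(1+\Lambda c^\theta)\sqrt{j\tau}\,\delta_0 .
\]
Choose $\Lambda=\max(2C_0,4C_1C_2)$. Then choose $c\le t_1$ with $\Lambda c^\theta\le1$ and $C_1\Lambda\sqrt c\le1/2$. This proves \eqref{k1} and closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abs}]
First suppose that $X_0,Y_0\in E_{R-4}$. Let
\[
\sigma_0=\zeta_0\wedge\inf\{t:\|X_t\|_E\vee\|Y_t\|_E\ge R-3\}>0 .
\]
For $j\ge1/t_0$ put $\tau=c/j$ and $a_n=\|2^{-j}+\sup_{t\le n\tau\wedge\sigma_0}|X_t-Y_t|_V\|_p$. Restart at time $n\tau$ and condition on $\{n\tau\le\sigma_0\}$. By \eqref{k2} and \eqref{mono}, $a_{n+1}\le(1+2C_1)a_n$. For every $t_*>0$ it follows that
\begin{equation}\label{stab}
\Big\|\sup_{t\le t_*\wedge\sigma_0}|X_t-Y_t|_V\Big\|_p\le(1+2C_1)^{1+jt_*/c}\big(2^{-j}+\|X_0-Y_0\|_p\big).
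\end{equation}
Choose $t_*$ with $(1+2C_1)^{t_*/c}<2$. If $X_0=Y_0$, letting $j\to\infty$ shows that $X=Y$ on $[0,t_*\wedge\sigma_0]$, an interval of positive length.

Now let $X_0=Y_0$ be arbitrary and $T=\inf\{t:X_t\ne Y_t\}$. On $\{T<\infty\}$ we have $X_T=Y_T\in E$, by Hypothesis \ref{h2}(i). If this event had positive probability, so would $\{T<\infty,\ X_T\in E_{R-4}\}$ for some $R$. Conditioning on the latter event and restarting at $T$, we would find that $X=Y$ beyond $T$. This contradiction proves pathwise uniqueness.

Weak solutions exist by Lemma~\ref{weak}. Weak existence and pathwise uniqueness imply strong existence, by the Yamada--Watanabe theorem in the general form of \cite{K}.
\end{proof}

\begin{remark}
For deterministic $x,y\in E_{R-4}$ with $|x-y|_V$ small, take $2^{-j}$ of the order of $|x-y|_V$. Then the right side of \eqref{stab} is at most $C|x-y|_V^{1-Ct_*}$ for $t_*\le1$. So the dependence on the initial point is locally H\"older, with an exponent close to one for short times.
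\end{remark}

\section{Examples}\label{examples}

\subsection{Evolution equations in a Hilbert space}

Consider \eqref{ou} under the assumptions of \cite{DFPR}. Thus $A$ is self-adjoint and negative definite, $(-A)^{-1+\delta}$ has finite trace for some $\delta\in(0,1)$, and $B:H\to H$ is bounded and Borel.

Take $E=V=H$, $G=I$ and $S_t=e^{tA}$. An isonormal Gaussian process identifies $H$, up to a constant factor in the norm, with a closed subspace of an $L^4$ space. Let
\[
N_{s,t}=\int_s^te^{(t-r)A}dW_r ,
\]
defined pathwise in each eigendirection. It does not depend on the state, so \eqref{b}, \eqref{c} and (iii) hold with zero on the left. For $\alpha<\delta/2$, the stochastic convolution $N_{0,t}$ is $\alpha$-H\"older continuous in $H$ and continuous in $D((-A)^\alpha)$; see \cite[Chapter 5]{DZ}. Since $N_{s,t}=N_{0,t}-S_{t-s}N_{0,s}$, this gives (i) and \eqref{a} for $\theta<\delta/2$. Theorem~\ref{abs} yields strong well-posedness of \eqref{ou} for every initial condition.

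\subsection{Singular equations: proof of Theorem \ref{main}}\label{sing}

Take $H=L^2$, $V=L^p$, $S_t=e^{t\Delta}$, $G(x)v=g(x)v$ and $b=G^{-1}B$. Give $E$ the Littlewood--Paley norm, for which $S_t$ is a contraction. In case (II), let $m\ge2$ bound the total degree of $F$. Define
\[
\beta=\eta\ \text{ in (I)},\qquad\beta=1+(m-1)\eta\ \text{ in (II)},\qquad\beta=2+2\eta\ \text{ in (III)},
\]
and $\eta'=\min(\eta,-d/p)$. Since $p>\max(2,d)$, for $\eta$ close enough to $1-d/2$ we have
\begin{equation}\label{par}
\beta+\eta'>0,\qquad\eta+d/p<1 .
\end{equation}
For example, in case (III) this means $\eta>-2/3$ and $2+2\eta>3/p$.

The embedding $L^p\subset\mathcal C^{-d/p}$ and the second inequality in \eqref{par} give \eqref{SV} for small $\theta$. In case (I), \eqref{G} follows from $\|y-S_ty\|_{L^\infty}\le Ct^{\eta/2}\|y\|_E$. So Hypothesis~\ref{h1} holds. We turn to Hypothesis~\ref{h2}.

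\medskip
\emph{Step 1. Known results.} We use the regularity structure of the equation, in which the noise symbol $\Xi$ has degree $-1-d/2-\kappa$, with $\kappa>0$ small and $\eta<1-d/2-\kappa$. Let $\|\cdot\|_\mu$ be the norm of the space $\mathcal D^{7/4,\mu}$ of modelled distributions on $(s,s+T]\times\T^d$, $T\le1$, with weight $\mu$ at time $s$ \cite[Section 6]{H}. It increases with $\mu$. Write $\mathcal R$ for the reconstruction operator, $\mathcal Sx$ for the lift of $S_{\cdot-s}x$, and $\mathcal P_s$ for integration against the heat kernel from time $s$.

The equation with $B=0$ is the fixed point problem
\begin{equation}\label{fix}
U=\mathcal Sx+\Psi_s+\mathcal P_s\mathbf F(U).
\end{equation}
In case (I), $\mathbf F(U)=F(U,\nabla U)+g(U)\Xi$ and $\Psi_s=0$. In the other cases, $\mathbf F(U)=F(U,\nabla U)$ and $\Psi_s$ is the lift of $\int_s^\cdot S_{\cdot-r}dW_r$. As in \cite[Section 9.4]{H}, the solution of the linear equation is then counted as part of the model. We use the following facts.
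\begin{itemize}
\item[(R1)] Let $\xi_\varepsilon=\chi_\varepsilon*\xi$, where $\chi$ is a smooth compactly supported mollifier. The BPHZ models $Z_\varepsilon$ of $\xi_\varepsilon$ converge in probability, on compact sets, to a model $Z$ that does not depend on $\chi$ \cite{BHZ,CH,HS}. For $Z_\varepsilon$, the function $\mathcal RU$ solves the classical equation driven by $\xi_\varepsilon$, with added counterterms that depend only on $u$ and $\nabla u$ \cite{BCCH}.
\item[(R2)] For $x$ and the model in bounded sets, \eqref{fix} has a unique solution $U^x$ for a uniform time $T$. It is bounded in $\|\cdot\|_\eta$ and Lipschitz in $x$ and in the model. Local solutions concatenate to a flow of maximal solutions \cite[Theorem 7.8, Proposition 7.11]{H}.
\item[(R3)] For noninteger $\mu<1$, $\|\mathcal Sv\|_\mu\le C\|v\|_{\mathcal C^\mu}$. A derivative lowers the weight by one. Weights add under products if the weight of each factor is at most the regularity of its sector. Composition with a smooth function is Lipschitz on bounded sets, for function-like sectors and weights in $[0,7/4]$. If $f$ has positive order and a weight $\mu>-2$ that is at most the regularity of its sector, then $\|\mathcal P_sf\|_0$ is at most $CT^a$ times the norm of $f$, for every $a<\min(1,1+\mu/2)$. See \cite[Propositions 6.12, 6.13, 6.15, Theorem 7.1, Lemmas 7.3, 7.5]{H}.
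\end{itemize}

\emph{Step 2. The flow.} Choose $\chi$ supported in negative times. Then the flow $\Phi^\varepsilon_{s,t}(x,w)$ of the mollified renormalized equation depends only on the increments of $w$ in $[s,t+C\varepsilon^2]$, and it commutes with time shifts. Choose $\varepsilon_n\to0$ along which the models converge almost surely on compact sets. Define $\Phi_{s,t}(x,w)$ as the limit of $\Phi^{\varepsilon_n}_{s,t}(x,w)$ if $\Phi^{\varepsilon_n}_{s,\cdot}(x,w)$ converges in $C([s,t];E)$, and as $\partial$ otherwise.

This map has the measurability and shift properties required in Hypothesis~\ref{h2}. By (R2), almost surely it is the maximal solution for the model $Z$, simultaneously for all $s$ and $x$.

\medskip
\emph{Step 3. Power counting.} In this step and the next, $C$ depends on $R$ and on a bound for the model. Almost surely, one such bound serves for $Z$ and all $Z_{\varepsilon_n}$, and for all $s$ in a compact set. Let $t=s+T$ and $\eta^+=\max(\eta,0)$.

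Let $U,\bar U$ be bounded in $\|\cdot\|_\eta$, and let $U'$ take values in the same sector. The expressions $\mathbf F(U)$ and $D\mathbf F(U)U'$ are sums of products of the following factors:
\[
\begin{array}{c|cccccc}
\text{factor}&U\text{ in (II), (III)}&\varphi(U)\text{ in (I)}&\nabla U&\Xi\text{ in (I)}&U'&\nabla U'\\\hline
\text{weight}&\eta&0&\eta-1&-3/2-\kappa&\eta'&\eta'-1
\end{array}
\]
Here $\varphi$ is a smooth function. No weight exceeds the regularity of the corresponding sector, so the weights add. All the products have positive order. The weight of $\mathbf F(U)$ is at least $\min(2\eta-2,-3/2-\kappa)$ in case (I), and at least $\eta+\beta-2$ otherwise. In all cases it exceeds $\eta^+-2$. The weight of $D\mathbf F(U)U'$ is at least $\eta'+\beta-2$, which exceeds $-2$ by \eqref{par}. For $\theta$ small enough, (R3) therefore gives
\begin{align}
\|\mathcal P_s\mathbf F(U)\|_0&\le CT^{\eta^+/2+2\theta},\label{r1}\\
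\|\mathcal P_s(D\mathbf F(U)U')\|_0&\le CT^{2\theta}\|U'\|_{\eta'},\label{r2}\\
\|\mathcal P_s((D\mathbf F(U)-D\mathbf F(\bar U))U')\|_0&\le CT^{2\theta}\|U-\bar U\|_\eta\|U'\|_{\eta'}.\label{r3}
\end{align}

Each modelled distribution $f$ on the left is function-like, so $\mathcal Rf$ is its coefficient of degree zero. Its positive degrees exceed $\eta$. By the definition of the norm,
\begin{equation}\label{rec}
\|\mathcal Rf(t)\|_{L^\infty}+T^{\eta^+/2}\|\mathcal Rf(t)\|_{\mathcal C^\eta}\le C\|f\|_0 .
\end{equation}
When $\eta>0$, one uses the local expansion for points at distance at most $\sqrt T$, and the supremum bound for the others.

\medskip
\emph{Step 4. Verification of (i) and (ii).} Bound \eqref{a} follows from \eqref{r1} and \eqref{rec} when $T$ is small. In cases (II) and (III) we also use the standard estimate $\|\int_s^tS_{t-r}dW_r\|_E\le CT^{2\theta}$, which holds almost surely, locally uniformly in $s$, if $4\theta<1-d/2-\eta$. Property (i) follows from (R2), \eqref{a} and the strong continuity of $S$.

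Let $x,x+v\in E_R$ with $v\in L^p$, and put $U'_x=U^{x+v}-U^x$. Its norm $\|U'_x\|_{\eta'}$ is finite because $\eta'\le\eta$. It satisfies
\begin{equation}\label{lin}
U'_x=\mathcal Sv+\int_0^1\mathcal P_s\big(D\mathbf F(U^x+\lambda U'_x)U'_x\big)\,d\lambda .
\end{equation}
For small $T$, \eqref{r2} lets us absorb the integral. This gives
\[
\|U'_x\|_{\eta'}\le C\|v\|_{\mathcal C^{\eta'}}\le C|v|_{L^p},\qquad\|U'_x-\mathcal Sv\|_0\le CT^{2\theta}|v|_{L^p}.
\]
Since $\mathcal R(U'_x-\mathcal Sv)(t)=N_{s,t}(x+v)-N_{s,t}(x)$, \eqref{rec} yields \eqref{b}.

Next subtract from \eqref{lin} the same identity with $y$ in place of $x$. By (R2), the arguments of $D\mathbf F$ differ by at most $C\|x-y\|_E$ in $\|\cdot\|_\eta$. Then \eqref{r2} and \eqref{r3} give
\[
\|U'_x-U'_y\|_0\le CT^{2\theta}\big(\|U'_x-U'_y\|_{\eta'}+\|x-y\|_E|v|_{L^p}\big).
\]
Absorbing the first term on the right and using \eqref{rec} proves \eqref{c}. All these bounds hold uniformly for the flows $\Phi^{\varepsilon_n}$ as well.

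\medskip
\emph{Step 5. Verification of (iii).} Let $\varepsilon=\varepsilon_n$ and $X^\varepsilon=\Phi^\varepsilon_{0,\cdot}(x,W^h)$. By absolute continuity, almost surely $X^\varepsilon\to X$ in $E$, uniformly on compact intervals preceding explosion.

The function $X^\varepsilon$ is smooth for positive times. It solves the mollified equation driven by $\xi_\varepsilon$, with the additional force $g(X^\varepsilon)h^\varepsilon$, where $h^\varepsilon=\chi_\varepsilon*h$. The classical nonlinear variation of constants formula gives, for $t-s$ small,
\[
X^\varepsilon_t-\Phi^\varepsilon_{s,t}(X^\varepsilon_s,W)=\int_s^tD\Phi^\varepsilon_{r,t}(X^\varepsilon_r,W)\,g(X^\varepsilon_r)h^\varepsilon_r\,dr .
\]
By \eqref{b} for $\Phi^\varepsilon$, replacing $D\Phi^\varepsilon_{r,t}$ with $S_{t-r}$ causes an error of at most $K(t-s)^\theta\int_s^t|h^\varepsilon_r|_{L^p}dr$ in $L^p$, with $K$ independent of $n$. Now $h^\varepsilon\to h$ in $L^1_{\rm loc}([0,\infty);L^p)$ and $g(X^\varepsilon)\to g(X)$ uniformly. By lower semicontinuity of the $L^p$ norm, (iii) follows in the limit.

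Theorem~\ref{abs} now gives the first two assertions of Theorem~\ref{main}. The last one holds because $Q_t(x,\cdot)$ is absolutely continuous with respect to $P_t(x,\cdot)$. \qed

\subsection{Some admissible drifts}

In the $\Phi^4_3$ equation, let $B(u)$ be the constant function $1$ if the spatial mean of $u$ is positive, and $0$ otherwise. Without noise, the constant solutions satisfy $\dot y=-y^3+\one_{\{y>0\}}$, and they can leave $0$ at any time. With noise there is exactly one solution, and it is global.

In all three cases one may take $B(u)=\varphi(k*u)$, with $k$ smooth and $\varphi$ bounded and Borel, and multiply it by the indicator of any Borel set of fields. In case (I) one may also take $B(u)=\varphi(u)$.

\begin{remark}
Theorem~\ref{main} does not cover drifts that are bounded only in $L^2$. Nor does it cover equations with terms $u\nabla u$ in dimension three, such as the three-dimensional Yang--Mills equation. We have not verified Hypothesis~\ref{h2} in these cases.
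\end{remark}

\appendix
\section{Appendix}

\subsection{Change of measure: proof of Lemma \ref{weak}}

Let $\widetilde W$ be a cylindrical Wiener process independent of $x$, and put $X=\Phi_{0,\cdot}(x,\widetilde W)$. Since $b$ is bounded in $H$,
\[
\mathcal M_t=\exp\Big(\int_0^t\langle b(X_r),d\widetilde W_r\rangle-\frac12\int_0^t|b(X_r)|_H^2\,dr\Big)
\]
is a martingale. On the canonical space it defines a new probability, under which $W=\widetilde W-\int_0^\cdot b(X_r)\,dr$ is a cylindrical Wiener process and $X$ solves \eqref{eq}. For deterministic $x$, let $\mathbb Q_x$ be the resulting law of $(X,W)$. It depends measurably on $x$. The density $q$ is the conditional expectation of $\mathcal M_t$ given $X_t$ under the original probability. Thus \eqref{chi} follows from $\E\mathcal M_t^2\le e^{Ct}$.

Conversely, let $X$ be any solution and put $\widetilde W=W+\int_0^\cdot b(X_r)\,dr$. Under $\mathcal M_t^{-1}\P$, the process $\widetilde W$ is a Wiener process on $[0,t]$, independent of $\F_0$. The processes $X$, $W$ and $\mathcal M$ are the same functionals of $(X_0,\widetilde W)$ as above. So the law of $(X,W)$ given $\F_0$ is $\mathbb Q_{X_0}$.

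The flow property for $\widetilde W$ shows that $(X_{T+\cdot},\vartheta_TW)$ solves \eqref{eq} in the filtration $(\F_{T+t})$. This gives the statement about stopping times.

Finally, $\E[\varphi(X_r)\mid\F_u]=Q_{r-u}\varphi(X_u)$ is adapted to the filtration generated by $X_0$ and $\widetilde W$. Under $\mathcal M_r^{-1}\P$, the process $\widetilde W$ has the predictable representation property in this filtration. The density $\mathcal M$ is adapted to it, so $W$ has that property under $\P$; compare \cite{FKK}. \qed

\subsection{Variation of constants: proof of Lemma \ref{var}}

Let $s=t_0<\dots<t_n=t$ be the uniform partition, and put $z_i=X_{t_i}-\Phi_{t_{i-1},t_i}(X_{t_{i-1}})$. By Hypothesis \ref{h2}(iii),
\[
z_i=\int_{t_{i-1}}^{t_i}S_{t_i-r}G(X_r)h_r\,dr+o(1/n)\qquad\text{in }V,
\]
uniformly in $i$. By the flow property,
\[
X_t-\Phi_{s,t}(X_s)=\sum_{i=1}^n\big[\Phi_{t_i,t}(X_{t_i})-\Phi_{t_i,t}(X_{t_i}-z_i)\big].
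\]
For large $n$, all the points $X_{t_i}-z_i$ lie in $E_R$, by \eqref{a}. By \eqref{b}, the $i$th term differs from $S_{t-t_i}z_i$ by at most $(t-s)^\theta|z_i|_V$ in $V$. Letting $n\to\infty$ gives \eqref{v1}.

By \eqref{b} and \eqref{SV}, for $i<n$ the $i$th term has norm at most $C(t-t_i)^{\theta-1/2}|z_i|_V$ in $E$. The last term is $z_n$, which tends to zero in $E$ by continuity. Letting $n\to\infty$ gives \eqref{v2}. \qed

\end{document}
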